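\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\el}{\varepsilon_{\mathrm{loc}}}
\newcommand{\pa}{\partial}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\hh}{\mathsf{h}}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\step}[1]{\par\smallskip\noindent\underline{#1:}\ }

\title{Quantization, universality and stability of ring blowup\\ for the axisymmetric Keller-Segel system}
\author{Claude}
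\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study arbitrary nonnegative axisymmetric solutions of finite mass to the parabolic-elliptic Keller-Segel system in $\R^d$, $d\ge3$. We prove that every singular ring off the axis is isolated and has cross-sectional mass $8\pi N$ with $N$ an integer. If $N=1$, the solution concentrates the planar stationary state at one universal rate, whose constant we determine. This blowup is stable under axisymmetric perturbations, and it occurs for every sufficiently large ring whose cross-section is a given density of mass between $8\pi$ and $16\pi$. In the plane, the same proof gives the universal rate at every singular point of mass $8\pi$, with no symmetry assumption.
\end{abstract}

\section{Introduction}
\subsection{Problem Setup}
For $d\ge2$, the parabolic-elliptic Keller-Segel system is
\begin{equation}\label{KS}
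\pa_tu=\nabla\cdot(\nabla u-u\nabla\Phi),\qquad -\Delta\Phi=u\qquad\text{in }\R^d\times(0,T),\tag{KS}
\end{equation}
where $\Phi$ is the Newtonian potential of $u$. It conserves mass and is invariant under $u\mapsto\lambda^2u(\lambda\,\cdot,\lambda^2t)$.

When $d\ge3$ we take $u$ axisymmetric. This means that it depends only on $x=(r,z)$, where $z$ is the last coordinate and $r$ is the distance to the $z$-axis. We put $\H=\{r>0\}$. A point of $\H$ represents a sphere of codimension two, which we call a ring. When $d=2$ we impose no symmetry, $x=(r,z)$ are Cartesian coordinates, and $\H=\R^2$.

Let $\Xc$ be the set of nonzero nonnegative functions in $L^1\cap L^\infty(\R^d)$ with this symmetry, with the topology of $L^1\cap L^\infty$. By the standard local theory, each $u_0\in\Xc$ generates a maximal solution on $[0,T)$. It is smooth and positive for $t>0$, depends continuously on $u_0$ on compact time intervals, and is unbounded if $T<\infty$. We call $a\in\H$ \emph{singular} if $u$ is unbounded on $B(a,\rho)\times(0,T)$ for every $\rho>0$. The singularity is of \emph{type II} if $(T-t)u$ is unbounded there too. Our purpose is to describe these singularities for general data.

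\subsection{Previous Results}
\textbf{The case $\mathbf{d=2}$.} The model of concentration is the stationary state
\[
U(y)=\frac8{(1+|y|^2)^2},\qquad\int_{\R^2}U=8\pi .
\]
Solutions concentrating $U$ in finite time were built in \cite{HV,RS,CGMN,BDDM2}. Collot, Ghoul, Masmoudi and Nguyen \cite{CGMN} obtained a blowup that is stable under nonradial perturbations, with scale
\begin{equation}\label{lambda*}
\lambda_*(t)=2e^{-\frac{2+\gamma}2}\sqrt{T-t}\;e^{-\sqrt{|\log(T-t)|/2}},
\end{equation}
where $\gamma$ is Euler's constant. Mizoguchi \cite{Mi} showed that all nonnegative \emph{radial} blowup solutions follow this law. Her proof uses comparison for the partial mass, which has no nonradial analogue; see the review \cite{BC}. For general solutions, the mass of a singular point is known to belong to $8\pi\mathbb N$ (Suzuki \cite{Su}, Chen, Li and Wang \cite{CLW}). A singularity of mass $16\pi$ with a different rate is constructed in \cite{CGMNcol}.

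\smallskip\noindent
\textbf{The case $\mathbf{d\ge3}$.} Several mechanisms coexist, among them self-similar blowup \cite{GS} and collapsing spheres \cite{CGMNring}. Hou, Nguyen and Song \cite{HNS} constructed, for $d=3$, a solution that blows up on a ring, with profile $U$ and scale $\lambda=e^{O(1)}\lambda_*$. They expect it to be stable among axisymmetric solutions. Buseghin, D\'avila, del Pino and Musso \cite{BDDM3} then constructed solutions with any finite number of prescribed rings and $\lambda\sim\lambda_*$. These two papers are the closest to ours. Both prove the existence of particular solutions.

\subsection{Statement of the Result}
\begin{theorem}[Classification]\label{T1}
Let $d\ge2$, $u_0\in\Xc$ and $T<\infty$. As $t\to T$, the measures $u(t)\,drdz$ converge weakly on $\H$ to a Radon measure $\mu_T$. Every singular point $a\in\H$ is isolated, and the following hold.
\begin{itemize}
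\item Quantization: $\mu_T(\{a\})=8\pi N(a)$ for a positive integer $N(a)$, and the singularity is of type II.
\item Universal law: if $N(a)=1$, then
\[
u(x,t)=\frac1{\lambda^2(t)}\big(U+\tilde u(t)\big)\Big(\frac{x-x_*(t)}{\lambda(t)}\Big),\qquad |x_*(t)-a|=o(\sqrt{T-t}),
\]
where, with $\tau=|\log(T-t)|$,
\begin{equation}\label{law}
\lambda(t)=\lambda_*(t)\big(1+O(\tau^{-1/2}\log^3\tau)\big).
\end{equation}
\item Convergence to the profile: in that case $\tilde u(t)\to0$ in $C^1_{\rm loc}(\R^2)$, and there is $\rho_0>0$ such that $\sup_{|y|\le\rho_0/\lambda(t)}(1+|y|)^\alpha|\tilde u(t,y)|\to0$ for every $\alpha<2$.
\end{itemize}
\end{theorem}

Let $\Oc_n$ be the set of $u_0\in\Xc$ such that $T<\infty$, the solution has at most $n$ singular points in $\H$, all with $N=1$, and it is bounded outside every neighborhood of these points.

\begin{theorem}[Stability]\label{T2}
Let $d\ge2$ and $n\ge1$. Then $\Oc_n$ is open in $\Xc$ and $T$ is continuous on it. Given $u_0\in\Oc_n$ and small discs around its singular points, every solution with data close enough to $u_0$ has at most one singular point in each disc and no other.
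\end{theorem}

\begin{theorem}[Explicit data]\label{T3}
Let $d\ge3$, and let $0\le v_0\in C_c(\R^2)$ have mass $m_0>8\pi$. For all large $R$, the solution with data $u_0(r,z)=v_0(r-R,z)$ blows up in finite time on finitely many rings off the axis. It is bounded away from them, and $\sum_aN(a)\le m_0/8\pi$. In particular $u_0\in\Oc_1$ if $m_0<16\pi$.
\end{theorem}

\noindent\textbf{Comments on the result.}\\
\textit{(i) Comparison with the constructions.} Within $\Xc$, the law found for special solutions in \cite{HNS,BDDM3} holds for every ring of multiplicity one, in every dimension. Theorem \ref{T2} proves the axisymmetric stability expected in \cite{HNS}. Theorem \ref{T3} gives existence without any closeness of the data to $U$. Our proofs use none of the earlier constructions. Unlike \cite{HNS}, we always assume nonnegativity and finite mass, and we measure $\tilde u$ on a fixed neighborhood of the ring.\\
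\textit{(ii) The planar case.} For $d=2$ the quantization is known. The universal law appears to be new: it removes the radial symmetry from \cite{Mi}. By \cite{CGMNcol}, the hypothesis $N=1$ cannot be dropped in this case.\\
\textit{(iii) The self-induced motion of a ring.} For $d\ge3$, a ring of thickness $\lambda$ moves towards the axis with speed of order $|\log\lambda|$. This drift has no a priori bound, so the planar theory does not apply directly. We control it by the free energy dissipation. Its sign is also what excludes faster blowup rates (Lemma \ref{slow}).\\
\textit{(iv) What is not proved.} We do not determine the rate when $N\ge2$. We say nothing about singularities on the axis, nor about perturbations that break the symmetry when $d\ge3$.\\
\textit{(v) Borrowed ideas.} The symmetrized weak formulation and the use of $\eps$-regularity go back to \cite{SS}. The study of parabolic rescalings follows \cite{Su,CLW}. Quantization for the Liouville equation goes back to \cite{LS}, and the holomorphic quantity in Lemma \ref{rigid} is classical for that equation. Gaussian moments appear in the blowup criteria of \cite{BZ}. The first step of Lemma \ref{slow} is a discrete form of an ODE lemma of Merle and Zaag \cite{MZ}. A nonlocal equation similar to \eqref{nonlocal} governs the scale in \cite{BDDM2}.

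\medskip\noindent
\textbf{Notation and conventions.} We put $k=d-2$. All integrals and differential operators are planar, and $e_r=(1,0)$. We write $\Psi_f=-\frac1{2\pi}\log|\cdot|*f$, $U_{\nu,y_*}=\nu^{-2}U((\cdot-y_*)/\nu)$ and $B_R=B(0,R)$. The cutoff $\chi$ is smooth, radial and nonincreasing, equal to $1$ on $B_1$ and to $0$ outside $B_2$. The letter $c$ denotes a small positive constant that may decrease from line to line. Constants may depend on $d$ and on an upper bound for the total mass. We write $A\approx B$ for $A\lesssim B\lesssim A$. Standard linear parabolic theory is used freely \cite{Li}.

\subsection{Strategy of the Proof}
\textit{Step 1: Control of the dissipation.} A localized free energy $F$ and its dissipation $D$ satisfy $F\ge-C\log(2+D)$. Hence $\int D\,dt$ diverges at most logarithmically. This limits the motion of the mass and gives the quantization.\\
\textit{Step 2: Closeness to $U$.} Near a mass $8\pi$ the energy $F$ is almost constant, so the dissipation is small. A rigidity lemma then shows that the solution is polynomially close to a rescaled $U$.\\
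\textit{Step 3: Moment equations.} Two Gaussian moments satisfy an almost closed system. Their difference is positive, which forces one of them to be positive and slowly decaying. A family of Gaussian moments then gives a nonlocal equation for $\lambda^2$, which we solve asymptotically.\\
\textit{Step 4: Stability.} The positivity of that moment is an open condition which forces blowup. Step 1 keeps the blowup near the original ring.

Steps 1 and 2 occupy Sections \ref{S2} and \ref{S3}, Step 3 is Section \ref{S4}, and Step 4 is Section \ref{S5}. Three time-independent lemmas are proved in the Appendix.

\section{Properties of the Localized Free Energy}\label{S2}
\subsection{Reduction to the Plane}
Fix $a\in\H$. By scaling and translation we may assume $a=(1,0)$. This preserves planar masses and changes $\tau$ by a constant, which does not affect \eqref{law}. With $J=u\nabla\Phi-\nabla u$, the equation has the two forms
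\begin{equation}\label{eq}
\pa_t(r^ku)=-\nabla\cdot(r^kJ),\qquad \pa_tu=\Delta u+\big(\tfrac kre_r-\nabla\Phi\big)\cdot\nabla u+u^2 .
\end{equation}
For $k\ge1$, integrating the Newtonian kernel over a ring gives
\[
\Phi(x)=\int_\H\Big(\frac{r_y}{r_x}\Big)^{k/2}\Gamma\Big(\frac{|x-y|}{\sqrt{r_xr_y}}\Big)u(y)\,dy,\qquad
\Gamma(\delta)=\frac1{2\pi}\int_0^\pi\frac{\sin^{k-1}\theta\,d\theta}{(\delta^2+2-2\cos\theta)^{k/2}} .
\]
The substitution $t=2\sin(\theta/2)$ shows that $\delta\Gamma'(\delta)=-\frac1{2\pi}+O(\delta)$, so $\Gamma=-\frac1{2\pi}\log\delta+O(1)$ for bounded $\delta$. Let $\Omega=B(a,1/2)$ and $\Psi=\Psi_{u1_\Omega}$, which is nonnegative on $\Omega$. Since $r_y/r_x=1+O(|x-y|)$, we obtain for all $k\ge0$
\begin{equation}\label{force}
\nabla\Phi=\nabla\Psi+b,\qquad b=-\frac k{2r}\Psi e_r+O(1)\qquad\text{on }B(a,1/4).
\end{equation}
For a density $f$ and a Lipschitz vector field $Y$, set
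\[
\Pc_f[Y]=\int f\,\nabla\cdot Y-\frac1{4\pi}\iint\frac{(Y(x)-Y(y))\cdot(x-y)}{|x-y|^2}f(x)f(y)\,dxdy .
\]
If $Y$ is supported in $B(a,1/4)$, symmetrization gives
\begin{equation}\label{weak}
\int J\cdot Y=\Pc_{u1_\Omega}[Y]+\int u\,b\cdot Y,\qquad|\Pc_{u1_\Omega}[Y]|\lesssim\|\nabla Y\|_\infty\int_{\operatorname{supp}Y}u .
\end{equation}

\begin{lemma}[$\eps$-regularity]\label{reg}
There is $\eps_0\in(0,1)$ with the following property. Let $B(x_0,\sigma)\subset B(a,1/4)$ and $t_1<t_0<T$, and suppose $\int_{B(x_0,\sigma)}u(t)\le\eps_0$ for $t\in[t_1,t_0]$. Then $u(x_0,t_0)\lesssim\sigma^{-2}+\sup_{B(x_0,\sigma)}u(t_1)$. If $t_0-t_1\ge\sigma^2$, then $|\pa_t^i\nabla^ju(x_0,t_0)|\le C_j\sigma^{-2-2i-j}$ for $i\le1$ and $j\ge0$.
\end{lemma}
\begin{proof}
Let $\delta(x,t)=\sigma-\max(|x-x_0|,\sqrt{t_0-t})$, and let $(x',t')$ maximize $\delta^2u$ on $\{\delta\ge0,\ t_1\le t\le t_0\}$. Suppose the maximum exceeds $16$, and put $\ell=u(x',t')^{-1/2}$. Then $u\le4\ell^{-2}$ on the backward cylinder of radius $2\ell$ at $(x',t')$, truncated at $t_1$. On the cylinder of radius $\ell$ we deduce $|\nabla\Psi|\lesssim1/\ell$ and $\Psi\lesssim\log(2/\ell)$. After rescaling, \eqref{eq} is therefore a linear equation with bounded coefficients. The local maximum principle gives
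\[
1\le C\big(\eps_0+\ell^2\sup u(t_1)\big),
\]
and the last term is absent if $t_0-t_1\ge\sigma^2$. Taking $\eps_0\le1/(2C)$ proves the bounds on $u$. The bounds on derivatives follow by alternating interior estimates for \eqref{eq} and for the Poisson equation.
\end{proof}

\begin{lemma}[Limit measure]\label{limit}
If $T<\infty$, the limit $\mu_T$ exists. Every singular point has mass at least $\eps_0$, so singular points are isolated.
\end{lemma}
\begin{proof}
Let $k\ge1$. Take $\phi=\phi(r)$ with $0\le\phi'\in C_c^\infty(7/8,9/8)$ and $\phi'(1)>0$. Take a partition of unity $\zeta_i(z)$ made of translates of one function with support of length $1/4$. Apply \eqref{weak}, translated in $z$, to each $r^k\phi'\zeta_ie_r$, and sum. With $\Psi_i\ge0$ the translated versions of $\Psi$, we get
\[
\frac d{dt}\int r^ku\phi\le C-\frac k2\sum_i\int r^{k-1}\phi'\zeta_i\,u\Psi_i .
\]
The integral on the left is bounded, so $u\Psi$ is integrable near $a$ up to time $T$. Hence, for all $k\ge0$, \eqref{weak} shows that $\int r^ku\varphi$ has an integrable time derivative for every test function $\varphi$ supported near $a$. This gives $\mu_T$. If $\mu_T(\{a\})<\eps_0$, a fixed disc around $a$ has mass less than $\eps_0$ for $t$ near $T$, and Lemma \ref{reg} applies.
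\end{proof}

\subsection{Dissipation Estimates}
For $\rho\le1/(32d)$, the \emph{window of radius $\rho$} is the rescaling $w(y,t)=\rho^2(u1_\Omega)(a+\rho y,\rho^2t)$. In a window, $J$ denotes the rescaled flux, and $r=1+\rho y_1$ satisfies $\frac34\le r^k\le\frac43$ on $B_8$. Put $f=\chi w$ and
\[
\tilde\Psi=r^{-k/2}\Psi_{r^{k/2}f},\qquad F=\int r^kf\big(\log w-\tfrac12\tilde\Psi\big),\qquad D=\int r^k\chi\frac{|J|^2}w .
\]
In the original variables we write $\Dc_\rho=\rho^{-2}D$. Thus $\Dc_\rho$ increases with $\rho$, and $\int\Dc_\rho\,dt$ equals the integral of $D$ in window time. By Cauchy's inequality,
\begin{equation}\label{transport}
\Big|\frac d{dt}\int r^kw\phi\Big|\lesssim\|\nabla\phi\|_\infty\sqrt D\qquad\text{if }\operatorname{supp}\phi\subset\overline B_1 .
\end{equation}
We shall use the hypothesis
\begin{equation}\label{H}
\rho\le\beta^2,\qquad w\le\beta\ \text{ on }\{\tfrac14\le|y|\le4\},\qquad\int_{|y|\ge4}\frac w{|y|}\le\beta.\tag{$H_\beta$}
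\end{equation}

\begin{lemma}\label{window}
Assume \eqref{H} with $\beta\le\beta_0$, and let $j_f=\nabla f-f\nabla\Psi_f$. With constants depending on $\beta_0$,
\begin{gather}
F'\le-\tfrac12D+C\sqrt\beta,\label{Fprime}\\
\|j_f\|_{L^1}+k\rho\int f|\Psi_f|\lesssim\sqrt D+\beta,\label{jbound}\\
F\ge-C\log(2+D).\label{Flower}
\end{gather}
\end{lemma}
\begin{proof}
On $B_3$ we have $\tilde\Psi=\Psi_f+O(\rho)$ and $\nabla\tilde\Psi=\nabla\Psi_f-\frac{k\rho}{2r}\Psi_fe_r+O(\rho)$. Also $\Psi=\Psi_f+O(|\log\rho|)$ and $|\nabla\Psi_{w-f}|\lesssim\beta$ there. So \eqref{force} gives
\begin{equation}\label{J}
J=w\nabla\tilde\Psi-\nabla w+O(\beta w).
\end{equation}
The interaction term in $F$ is a symmetric quadratic form, so
\[
F'=\int r^kJ\cdot\nabla\big[\chi(\log w+1-\tilde\Psi)\big]=-D+O(\beta\sqrt D)+\int r^k(J\cdot\nabla\chi)(\log w+1-\tilde\Psi).
\]
On the support of $\nabla\chi$, both $\tilde\Psi$ and $\nabla\tilde\Psi$ are bounded. Insert \eqref{J} and integrate the term $\nabla w$ by parts. The last integral is then at most $C\int_{1\le|y|\le2}w(1+|\log w|)\lesssim\sqrt\beta$. This proves \eqref{Fprime}.

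By \eqref{J}, $\|j_f+\frac{k\rho}{2r}f\Psi_fe_r\|_{L^1}\lesssim\sqrt D+\beta$. Since $\int j_f=0$ and $\Psi_f\ge-C$ on $B_2$, we obtain \eqref{jbound}. Finally $w\ge f$, so \eqref{Flower} follows from \eqref{jbound} and Lemma \ref{static}.
\end{proof}

\begin{lemma}[Control of the dissipation]\label{diss}
Suppose $(H_{\beta_0})$ holds on an interval $[t_0,t_1)$ of length at most $1$, and $F(t_0)\le F_0$. Then for $t\in[t_0,t_1)$, with $C=C(\beta_0,F_0)$,
\[
-F(t)\le C\log\frac2{t_1-t},\qquad\int_{t_0}^tD\le C\log\frac2{t_1-t},\qquad\int_{t_0}^{t_1}\sqrt D\le C(t_1-t_0)^{1/3}.
\]
\end{lemma}
\begin{proof}
By \eqref{Fprime} and \eqref{Flower}, $(-F)'\ge\frac14e^{-F/C}$ whenever $-F$ is large. As $F$ stays finite before $t_1$, the first bound follows. Integrating \eqref{Fprime} gives the second. The third follows from the second by Cauchy's inequality on the intervals where $t_1-t\approx2^{-i}(t_1-t_0)$.
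\end{proof}

\section{Quantization and Blowup Profile}\label{S3}
\subsection{Closeness to the Stationary State}
Let $F_*=\int U(\log U-\frac12\Psi_U)$.

\begin{proposition}[Profile]\label{profile}
Let $I'\Subset I$ be intervals of window time with $|I|\le1$. Suppose that $\int_ID\le C_0$, and that at each time in $I$: \eqref{H} holds, $|\int f-8\pi|\le\beta$, and some disc of radius $\beta$ has $f$-mass at least $1$. Let $y_*$ be a maximum point of $f$, and let $\nu^2=8/\max f$. If $\beta$ is small enough, then on $I'$
\begin{gather}
\nu+|F-F_*|+\int_{I'}D+\|f-U_{\nu,y_*}\|_{L^1}\lesssim\beta^c,\label{P1}\\
|\nabla^jf|\le C_j\nu^{-2-j},\qquad f\lesssim|y-y_*|^{-2},\label{P2}\\
\int f\log^2\Big(2+\frac{|y-y_*|}\nu\Big)\lesssim1+D+|\log\nu|^2\Big|\int f-8\pi\Big|,\qquad k\rho|\log\nu|\lesssim\sqrt D+\beta .\label{P3}
\end{gather}
The constants and the threshold for $\beta$ depend on $C_0$ and $\operatorname{dist}(I',\pa I)$.
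\end{proposition}
\begin{proof}
We shrink $I$ slightly at each step.

\step{Regularity}
Let $|y|\le\frac12$ and $\sigma\le\frac14$, and suppose $\int_{B(y,\sigma)}w(t)\le\eps_0/4$. By \eqref{transport}, the mass of $B(y,\sigma/2)$ stays below $\eps_0$ for $|t'-t|\le2c\sigma^2$. Lemma \ref{reg} gives
\begin{equation}\label{localreg}
|\pa_t^i\nabla^jw(y,t')|\lesssim\sigma^{-2-2i-j}\qquad\text{for }|t'-t|\le c\sigma^2 .
\end{equation}
For $\frac12\le|y|\le2$, the derivatives are bounded by \eqref{H} and Lemma \ref{reg}. Take for $\sigma$ the least radius of a disc of $f$-mass $\eps_0/4$. Then $\max f\approx\sigma^{-2}$, so $\nu\approx\sigma\le\beta$. Thus $\tilde f=\nu^2f(y_*+\nu\,\cdot)$ is bounded in every $C^j$, and $|\pa_tf|\lesssim\nu^{-4}$ on a time interval of length $c\nu^2$ around $t$. Note that $|y_*|\le\frac14$.

\step{Rigidity}
By \eqref{jbound}, $\|j_{\tilde f}\|_{L^1}\lesssim\nu\sqrt{1+D}$. Suppose that $\nu\sqrt{1+D}\le\eta$ with $\eta$ small. Lemma \ref{rigid} gives, with $R=\eta^{-c}$,
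\begin{equation}\label{core}
|\tilde f-U|\lesssim R^{-4}\ \text{ on }B_R,\qquad\int_{|y-y_*|\ge R\nu/2}f\lesssim R^{-2}+\Big|\int f-8\pi\Big| .
\end{equation}
If $\nu D\le1$, this applies with $\eta=\sqrt{2\nu}$ and gives the first bound in \eqref{P3}. If $\nu D>1$, that bound holds because $|\log\nu|^2\lesssim D$. The second bound in \eqref{P3} follows from \eqref{jbound}, since $\tilde f\gtrsim1$ on a disc of fixed size.

\step{The energy at times of bounded dissipation}
Suppose $D\le C_1$, and use \eqref{core} with $\eta=C\nu$. Let $f_1$ be the restriction of $f$ to $B(y_*,R\nu)$, and let $f_2=f-f_1$. Then $m_2=\int f_2\lesssim\beta+R^{-2}$. Applying \eqref{localreg} with $\sigma=|y-y_*|/4$ gives $f\lesssim|y-y_*|^{-2}$. It follows that $\big|\log|\cdot|\big|*f\lesssim\log(8/|y-y_*|)$ on $B_2$. Let $M(\sigma)=\int_{B(y_*,\sigma)}f$ and
\[
Z=\int f_2\log\frac8{|y-y_*|}=\int_{R\nu}^8\big(M(\sigma)-M(R\nu)\big)\frac{d\sigma}\sigma .
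\]
The range $\sigma\ge\beta$ contributes $O(m_2|\log\beta|)$. By \eqref{dini} and $M(R\nu)=8\pi+O(R^{-2})$, the range $\sigma\le\beta$ contributes $O(\beta+m_2+R^{-2}|\log\nu|)$. Hence $Z\lesssim\beta^c$. The terms of $F$ that contain $f_2$ are $O(Z+\sqrt{m_2})$. So, with $\tilde f_1=\tilde f1_{B_R}$,
\[
F=\int r^k\tilde f_1\Big(\log\tilde f_1-\frac12\Psi_{\tilde f_1}+\Big(2-\frac{M(R\nu)}{4\pi}\Big)|\log\nu|\Big)+O(\beta^c)=F_*+O(\beta^c),
\]
where the last step uses \eqref{core} and $r^k=1+O(\rho)$.

\step{All times}
For $C_1$ large there are times with $D\le C_1$ on both sides of $I'$. Between them, \eqref{Fprime} gives $|F-F_*|+\int D\lesssim\beta^c$. Given $t\in I'$, we can therefore find $t'$ with $|t'-t|\le\beta^{c/2}\nu^2$ and $\nu^2D(t')\lesssim\beta^{c/2}$. By \eqref{core}, $\tilde f(t')$ is within $C\beta^c$ of $U$ in $L^1$, for a smaller $c$. The gradient bound gives the same in $L^\infty$.

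The bound on $\pa_tf$ transfers this $L^\infty$ estimate to time $t$. The maximum of $U$ is nondegenerate, so changing to the normalization at time $t$ costs only another power of $\beta$. Since $|\int f-8\pi|\le\beta$, we obtain \eqref{P1}. Finally, \eqref{P1} allows us to take $\sigma=|y-y_*|/4$ in \eqref{localreg} when $|y-y_*|\ge C\nu$. This completes \eqref{P2}.
\end{proof}

\subsection{Limits at the Parabolic Scale}
Let $a$ be singular, and put $m=\mu_T(\{a\})$ and $\rho(t)=K\sqrt{T-t}$. We call a time $t$ \emph{tame} if
\begin{equation}\label{tame}
\int_t^{t'}\Dc_{\rho(t)}\le C_*\log\frac{2\rho(t)^2}{T-t'}\qquad\text{for all }t'\in(t,T).
\end{equation}
Since $a$ is isolated, $(H_{\beta_0})$ holds up to time $T$ in a window of fixed radius $\rho_0$, for some $\beta_0$. Lemma \ref{diss} gives $\int^t\Dc_{\rho_0}\le C_1|\log(T-t)|$. The function $\int^t\Dc_{\rho_0}-2C_1|\log(T-t)|$ thus tends to $-\infty$, and there are times $t_n\to T$ at which it dominates all its later values. These times are eventually tame if $C_*\ge2C_1$.

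We fix such a $C_*$, larger also than the constant $C(1,F_*+1)$ of Lemma \ref{diss}. At a tame time, the dyadic argument of that lemma gives $\int\sqrt D\lesssim\sqrt{C_*}K^{-2/3}$ over the remaining window time. By \eqref{transport}, we can then fix $K\ge5$ so that $\int r^kw\,\chi(100y)$ varies by at most $\eps_0/4$ between any tame time and $T$.

\begin{lemma}\label{tangent}
Let $t_n\to T$ be tame, and let $w_n$ be the window of radius $\rho(t_n)$, with time origin at $T$. Along a subsequence, $w_n(t)\rightharpoonup\mu_t$ locally uniformly for $t\in(-K^{-2},0]$. Each $\mu_t$ is a finite sum of Dirac masses in $\overline B_{1/50}$, of total mass $m$. For almost every $t$, each of them has mass $8\pi$. Moreover $w_n\to0$ locally uniformly on $\{|y|>1/50\}\times(-K^{-2},0]$.
\end{lemma}
\begin{proof}
By Lemma \ref{limit}, $w_n(0^-)\rightharpoonup m\delta_0$, and $\int_{B_R}w_n(t)\le m+o(1)$ for each $R$, uniformly in $t$. By the choice of $K$, the mass of $B_R\setminus B_{1/50}$ is below $\eps_0$. So $w_n$ and its derivatives are locally bounded on $\{|y|>1/50\}\times(-K^{-2},0]$. In $B_1$, \eqref{transport} and \eqref{tame} give weak equicontinuity up to $t=0$. Hence a weakly continuous limit $\mu_t$ exists, and $\mu_0=m\delta_0$.

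The set $\Sigma=\{(y,t):\mu_t(\{y\})\ge\eps_0\}$ is closed, and its time slices are finite. Outside $\Sigma$, Lemma \ref{reg} shows that $\mu_t$ has a density $\bar w\ge0$ and that the rescaled drift in \eqref{eq} is locally bounded. So $\pa_t\bar w\ge\Delta\bar w-C|\nabla\bar w|$ locally. As $\bar w(\cdot,0)=0$, the strong maximum principle gives $\bar w=0$ for $|y|>1/50$. The complement of a finite set is connected, so the same principle gives $\bar w=0$ on every time slice. There is then no flux through $|y|=1/2$ in the limit, and the total mass is $m$.

It follows that \eqref{H} holds with $\beta\to0$, locally uniformly in $t\in(-K^{-2},0]$. By Fatou's lemma, $\liminf D_n(t)<\infty$ for almost every $t$. At such a time, use \eqref{jbound}, pass to the limit in \eqref{poho} centered at an atom, and let $\sigma\to0$. The atom has mass $8\pi$.
\end{proof}

Hence $m\in8\pi\mathbb N$. The limit is atomic, so the singularity is of type II. This proves the first item of Theorem \ref{T1}.

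\begin{corollary}\label{simple}
Let $m=8\pi$ and $s=T-t$. Then $s\,u(a+\sqrt s\,\cdot,t)\rightharpoonup8\pi\delta_0$ as $t\to T$, and $\int_{T-e^3s}^{T-e^{-3}s}\Dc_{5\sqrt s}\,dt'$ stays bounded.
\end{corollary}
\begin{proof}
For any sequence of tame times tending to $T$, the limit $\mu_t$ is a single atom for almost every $t$, hence for every $t$. So Proposition \ref{profile} applies with $\beta\to0$ on compact subintervals of $(-K^{-2},0)$, both in the window of radius $\rho(t_n)$ and in that of radius $\rho(t_n)/2$.

In the first window it gives $\int D\to0$. By \eqref{transport}, $\mu_t$ is constant, so it equals $8\pi\delta_0$.

In the second window it gives $F\le F_*+1$ at the time $t_n'=T-(T-t_n)/4$, and $(H_1)$ holds from $t_n'$ up to $T$. By Lemma \ref{diss}, $t_n'$ is tame for large $n$.

Thus, for every tame time $t$ close enough to $T$, the time $T-(T-t)/4$ is tame too. We obtain a geometric sequence of tame times, and both claims follow.
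\end{proof}

\section{Derivation of the Blowup Law}\label{S4}
\subsection{Moment Equations}\label{S41}
We shall need this subsection for perturbed solutions too. Consider a family of solutions and of times $t<T'$, with $s=T'-t\to0$, and put $\tau=-\log s$. Assume that for a fixed small $\rho_0$, uniformly for $t'\in[T'-e^3s,T'-e^{-3}s]$,
\begin{equation}\label{S}
\begin{gathered}
u\le C\ \text{ on }\{\rho_0/2\le|x-a|\le3\rho_0\},\qquad\int_{B(a,3\rho_0)}u\le8\pi+\eps_0/2,\\
s\,u(a+\sqrt s\,\cdot,t')\rightharpoonup8\pi\delta_0,\qquad\int\Dc_{5\sqrt s}\,dt'\le C .
\end{gathered}\tag{S}
\end{equation}
By Corollary \ref{simple}, \eqref{S} holds with $T'=T$ at a singular point of mass $8\pi$.

Let $\bar u=\chi((x-a)/\rho_0)u$ if $k\ge1$. On its support, \eqref{force} holds with $\Psi=\Psi_{\bar u}$. If $k=0$ we take $\bar u=u$, so that $b=0$. Put
\[
\phi_1=e^{-|y|^2/4},\qquad\phi_0=\big(1+\tfrac14|y|^2\big)\phi_1,\qquad\phi_2=(1-\chi)\big(|y|^{-1}+6|y|^{-3}\big).
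\]
By \eqref{S}, the function $\xi\mapsto\int\bar u\,\phi_1((x-\xi)/\sqrt s)$ has a nondegenerate local maximum at a point $\xi(t)=a+o(\sqrt s)$, which is $C^1$ in $t$. From now on $w(y)=s\,\bar u(\xi+\sqrt sy)$, so that
\begin{equation}\label{center}
\int w\nabla\phi_1=0 .
\end{equation}
Define
\[
A=\int w\phi_0-8\pi,\quad B=\int w\phi_1-8\pi,\quad V=A-B=\frac14\int w|y|^2\phi_1>0,\quad E=\int w\phi_2,
\]
and, with $\psi=|y|^2(1+|y|^2)^{-2}$,
\[
X=|A|+|B|,\qquad\eps=X+E+\sqrt s,\qquad\el=X+\int w\psi .
\]
Then $\eps\to0$ and $\int w\min(|y|^2,|y|^{-1})\lesssim\eps$. Moreover $\el\le C_\delta X+\delta E$ for every $\delta>0$.

Let $x_*$ be a maximum point of $u$ on $B(a,2\rho_0)$, and put
\[
\lambda^2=\frac8{u(x_*)},\quad\nu=\frac\lambda{\sqrt s},\quad y_*=\frac{x_*-\xi}{\sqrt s},\quad L=|\log\lambda|,\quad v=k\sqrt sL,\quad D=s\Dc_{5\sqrt s}.
\]
By \eqref{S} and Lemma \ref{reg}, $u\lesssim1/s$ on $\{\sqrt s\le|x-a|\le2\rho_0\}$, and there is a corresponding gradient bound. So the maximum is attained in the window of radius $5\sqrt s$. Let $\bar\eps=\sup_{|\tau'-\tau|\le2}\eps(\tau')$. Interpolating between the mass and the gradient bound, we see that Proposition \ref{profile} applies in this window with $\beta=C\bar\eps^{1/3}$. With $\omega=\bar\eps^{\,c}$, it gives
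\begin{gather}
\nu+\int_{B_1}|w-U_{\nu,y_*}|+\int_\tau^{\tau+1}(D+v^2)\lesssim\omega,\qquad v\lesssim\sqrt{1+D},\label{N1}\\
\int_{B_1}w\log^2(2+|y-y_*|/\nu)\lesssim1+D+L^2\el .\label{N2}
\end{gather}
Testing \eqref{N1} with $\min(|y|^2,\nu^2/\omega)$, and using the mass in $B(y_*,\nu)$, we find
\begin{equation}\label{N3}
\nu^2\log(1/\omega)+|y_*|^2\lesssim V .
\end{equation}
For each large $R$, Cauchy's inequality gives $\int_{B_1}w|y-y_*|\lesssim R\nu+\sqrt{(R^{-2}+\omega)V}$. So this integral is $o(\sqrt V)$. By \eqref{center}, $y_*=o(\sqrt V)$ too. Hence
\begin{equation}\label{N4}
\mathfrak m:=\int_{B_1}w|y|=o(\sqrt V).
\end{equation}

Call a smooth radial function $\phi$ \emph{admissible} if $|\nabla^j\phi|\lesssim(1+|y|)^{-1-j}$ for $j\le4$. Write $\nabla\phi=\hh(|y|^2)y$ and
\[
\Lc_0\phi=\Delta\phi-4\hh,\qquad\Lc=\Lc_0+\tfrac12y\cdot\nabla,\qquad\Nc_w[\phi]=\Pc_w[\nabla\phi]-\langle w-8\pi\delta_0,\Lc_0\phi\rangle .
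\]
A direct computation gives
\begin{equation}\label{eigen}
\Lc\phi_0=0,\qquad\Lc\phi_1=\phi_1,\qquad\Lc\phi_2\le-\tfrac12\phi_2+C1_{\{1\le|y|\le12\}} .
\end{equation}
We have $\frac d{dt}\int u\varphi=\int J\cdot(\nabla\varphi-\frac kr\varphi e_r)$ for a fixed function $\varphi$. By \eqref{weak}, this yields
\begin{gather}
s\frac d{dt}\int w\phi=\frac12\int w\,y\cdot\nabla\phi+\Pc_w[\nabla\phi]+\Rc[\phi],\label{identity}\\
\Rc[\phi]=\sqrt s\int w(b-\dot\xi)\cdot\nabla\phi-k\sqrt s\,\Pc_w\Big[\frac\phi re_r\Big]-ks\int w\phi\frac{b\cdot e_r}r+O(ks).\label{R}
\end{gather}
The term $O(ks)$ comes from the cutoff, on whose gradient $u$ and $\nabla\Phi$ are bounded. The identity uses neither \eqref{center} nor the radial symmetry of $\phi$. It remains valid if $s$ is replaced throughout by another positive function of $t$ with derivative $-1$.

\begin{lemma}[Moment equations]\label{moments}
Assume \eqref{S}. There is $g\ge0$ with $g\approx ksL$ such that, for admissible $\phi$,
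\begin{gather*}
\frac d{d\tau}\int w\phi=\langle w-8\pi\delta_0,\Lc\phi\rangle+\phi(0)g+e[\phi],\\
|e[\phi]|\le o(X+\eps^2+g)+Cv\el+Ck\sqrt s\big(\eps+\sqrt{V(1+D)}\big).
\end{gather*}
\end{lemma}
\begin{proof}
By Lemma \ref{kernel} and \eqref{N4}, $|\Nc_w[\phi]|\lesssim(\mathfrak m+\eps)(\mathfrak m+\el)=o(X+\eps^2)$. It remains to estimate $\Rc[\phi]$.

\step{Motion of the center}
Apply \eqref{identity} to $\pa_i\phi_1$. The left side vanishes. The derivative of $\nabla\pa_i\phi_1$ vanishes at $0$, so the first two terms on the right are $O(\mathfrak m+\eps)$. Also $|b|\lesssim kL$, and $\int w\nabla^2\phi_1=-4\pi\,\mathrm{Id}+o(1)$. Hence
\begin{equation}\label{xidot}
\sqrt s|\dot\xi|\lesssim\sqrt V+\eps+v .
\end{equation}
By \eqref{center}, $|\int w\nabla\phi|\lesssim\el$. Let $b_*=-\frac k{2r(\xi)}\Psi(x_*)e_r$. Then
\begin{equation}\label{driftone}
\sqrt s\Big|(b_*-\dot\xi)\cdot\int w\nabla\phi\Big|\lesssim(\sqrt V+\eps+v)\el\le o(X+\eps^2)+v\el .
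\end{equation}

\step{Variation of the drift}
For $k\ge1$, the bound $\bar u\le8\lambda^{-2}$ gives $|\Psi-\Psi(x_*)|\lesssim\log(2+|y-y_*|/\nu)$. So $|b-b_*|\lesssim k\log(2+|y-y_*|/\nu)+k\sqrt{1+D}$ on $B_1$. Outside $B_1$ we use $|b-b_*|\lesssim kL$. By Cauchy's inequality and \eqref{N2},
\begin{equation}\label{drifttwo}
\sqrt s\int w|b-b_*||\nabla\phi|\lesssim v\el+k\sqrt{sV(1+D)} .
\end{equation}

\step{Curvature terms}
We have $|\phi(x)-\phi(y)|\lesssim|x-y|(\sqrt{\psi(x)}+\sqrt{\psi(y)})$. So the second term of \eqref{R} is $O(k\sqrt s(\mathfrak m+\eps))$. By \eqref{force}, the third term is $\phi(0)g+O(ks+ksL\eps)$, where
\[
g=\frac{k^2s}2\int w\phi_1\frac\Psi{r^2}.
\]
Since $0\le\Psi\lesssim L$, and $\Psi\gtrsim L$ where $|y-y_*|\le\nu$, we have $g\approx ksL$.
\end{proof}

In particular, by \eqref{eigen} and \eqref{N1}, there is a function $\delta_1(\tau)$ with $\int_\tau^{\tau+1}\delta_1\to0$ such that
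\begin{equation}\label{crude}
|A_\tau|+|B_\tau-B|\le\delta_1\eps,\qquad E_\tau\le-\tfrac12E+CV+\delta_1\eps .
\end{equation}

\subsection{Exclusion of Fast Decay}
In the rest of this section, $a$ is a singular point of mass $8\pi$ and $T'=T$.

\begin{lemma}[Slow decay]\label{slow}
For large $\tau$ we have $A>0$ and $\eps\approx A$. Moreover $B=o(A)$ and $A=e^{-o(\tau)}$.
\end{lemma}
\begin{proof}
\step{A dichotomy}
Let $\tilde E=E+\sqrt s$, and denote values at $\tau=n$ by a subscript. By \eqref{crude} and Gronwall's inequality, $\eps\lesssim\eps_n$ on $[n,n+1]$, and
\[
A_{n+1}=A_n+o(\eps_n),\quad B_{n+1}=eB_n+o(\eps_n),\quad\tilde E_{n+1}\le e^{-1/2}\tilde E_n+C_2X_n+o(\eps_n).
\]
Put $\kappa=1/(10C_2)$, and fix $\delta\in(0,1)$. Suppose $|B_n|\ge\delta(|A_n|+\kappa\tilde E_n)$ for some large $n$. Then the same holds for $n+1$, and $|B_{n+1}|\ge2|B_n|$. This contradicts $B\to0$. So $B_n=o(|A_n|+\tilde E_n)$.

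Next, for fixed $C_3\ge10C_2$ and large $n$, the inequality $\tilde E_n\le C_3|A_n|$ passes from $n$ to $n+1$. If it holds for some $C_3$ and infinitely many $n$, then $\eps\approx|A|$, $B=o(A)$ and $A_{n+1}/A_n\to1$. Since $A-B=V>0$, the lemma follows. Otherwise $X_n=o(\tilde E_n)$, and
\begin{equation}\label{fast}
\eps\le e^{-\tau/2+o(\tau)} .
\end{equation}
We show that \eqref{fast} is impossible.

\step{Improved decay}
Under \eqref{fast}, $\omega$ decays exponentially. Note that $g\approx\sqrt s\,v$. So $g$, and all terms in the bound for $e[\phi]$ other than $o(X)$, have integrals over $[\tau,\tau+1]$ of size $O(e^{-\theta\tau})$, for some $\theta>1/2$. Since $A,B\to0$,
\begin{equation}\label{backward}
A(\tau)=-\int_\tau^\infty(g+e[\phi_0])\,d\tau',\qquad B(\tau)=-\int_\tau^\infty e^{\tau-\tau'}(g+e[\phi_1])\,d\tau' .
\end{equation}
Thus $X\le o(1)\int_\tau^\infty X+Ce^{-\theta\tau}$. With \eqref{fast}, Gronwall's inequality gives $X\lesssim e^{-\theta\tau}$. The equation for $E$ then gives $E\lesssim\sqrt s$. Therefore $\eps\lesssim\sqrt s$, $\el=o(\sqrt s)$ and $v\el=o(g)$. For every $\delta>0$ and all large $\tau$, we obtain
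\[
|e[\phi_0]|+|e[\phi_1]|\le\delta(X+g+s)+C_\delta ks(1+D).
\]

\step{The contradiction}
Let $S=\int_\tau^\infty g$, and let $\Xi=\delta(\int_\tau^\infty X+S)+(\delta+kC_\delta)e^{-\tau}$, which is decreasing. From \eqref{backward},
\[
X\lesssim S+\Xi,\qquad V+\int_\tau^\infty(1-e^{\tau-\tau'})g\,d\tau'=O(\Xi).
\]
Both terms on the left of the last equation are nonnegative. Hence $(X+S)(\tau+1)\lesssim\Xi(\tau)$. The finite quantity $Y(\tau)=\sup_{\tau'\ge\tau}e^{(\tau'-\tau)/4}(X+S)(\tau')$ therefore satisfies
\[
Y(\tau+1)\le C\delta Y(\tau)+C(\delta+kC_\delta)e^{-\tau}.
\]
For small $\delta$, this gives $\limsup e^\tau(X+S)\le C(\delta+kC_\delta)$.

If $k\ge1$, this is absurd: $L\ge\tau/2$, so $S\gtrsim\tau e^{-\tau}$.

If $k=0$, it gives $V=o(e^{-\tau})$. But $u\ge c>0$ on a small circle around $a$ for $t\in[T/2,T)$, by Harnack's inequality in the region where $u$ is bounded. The minimum principle for \eqref{eq} extends such a bound to the disc. So $V\gtrsim e^{-\tau}$, a contradiction.
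\end{proof}

\subsection{The Nonlocal Equation for the Scale}
Put $q=2\pi\nu^2$ and $\ell=\log(1/A)$. By Lemma \ref{slow} we now have $\omega\lesssim A^c$, and $s$ is smaller than every power of $A$. By \eqref{N3}, $q\lesssim A/\ell$, so $\int U_{\nu,y_*}\min(|y|^2,|y|^{-1})\lesssim A$. Comparing $w$ with $U_{\nu,y_*}$ in \eqref{center} by Cauchy's inequality, we get $|y_*|^2\lesssim A^{1+c}$.

For $A\le\theta\le1$, let $w_\theta=\theta w(\sqrt\theta\,\cdot)$. Lemma \ref{kernel}(ii) applies to $w_\theta$ with $\alpha=CA/\theta$, and gives
\begin{equation}\label{Ntheta}
\Nc_{w_\theta}[\phi]=8\hh'(0)\frac q\theta+O\big(A^{1+c}/\theta+(A/\theta)^{3/2}\big).
\end{equation}
Here $\hh'(0)=-\frac18$ for $\phi_0$, and $\hh'(0)=\frac18$ for $\phi_1$. Take $\theta=1$, and bound $\Rc$ as in Lemma \ref{moments}, using the first inequality in \eqref{driftone}. We obtain
\begin{equation}\label{fine}
A_\tau=-q+e_0,\qquad B_\tau=B+q+e_1,\qquad\int_\tau^{\tau+1}(|e_0|+|e_1|)\lesssim A^{1+c}.
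\end{equation}
In particular $\log A$ changes by $O(1/\ell)$ in unit time, and $B=O(A/\ell)$.

\begin{proposition}\label{relation}
With $\gamma$ Euler's constant, $A=q\big(\log(8\pi/q)-\gamma-1+O(\ell^{-1}\log^2\ell)\big)$.
\end{proposition}
\begin{proof}
Fix a time $t_*$ and let $s_*=T-t_*$. Unless an argument is shown, $A,B,V,q,\ell$ are taken at $t_*$. We use $\varsigma=(T-t)/s_*\in[\frac12,\Lambda]$ as time variable, where $\Lambda=\ell^2$. On this range $A(\varsigma)=A(1+O(\ell^{-1}\log\ell))$. Put
\[
p(\varsigma)=\varsigma q(\varsigma)=\frac{2\pi\lambda^2(t)}{s_*},\qquad G(\varsigma,\theta)=\theta\Big(\int\bar u\,e^{-|x-\xi(t)|^2/(4\theta s_*)}\,dx-8\pi\Big).
\]
Then $G$ is convex in $\theta$, $G(\varsigma,\varsigma)=\varsigma B(\varsigma)$ and $\pa_\theta G(\varsigma,\varsigma)=A(\varsigma)$. For $\theta\approx\varsigma$ we have $|\pa_\theta G|\lesssim A$ and $\pa_\theta^2G\lesssim A/\varsigma$. Let $\theta_0=A^{1-c_1}$, where $c_1>0$ is fixed and less than half the exponent in $\omega\lesssim A^c$.

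\step{The nonlocal equation}
Let $\frac12\le\varsigma\le3$ and $\varsigma\le\varsigma_1\le\Lambda$. We follow $G(\varsigma',\varsigma'-\varsigma+\theta_0)$ as $\varsigma'$ decreases from $\varsigma_1$ to $\varsigma$. Use \eqref{identity} with $s$ replaced by $\vartheta s$, where $\vartheta=(\varsigma'-\varsigma+\theta_0)/\varsigma'\le1$. Since $\Lc\phi_1=\phi_1$, the derivative of $G$ with respect to $-\varsigma'$ is $\Nc_{w_\vartheta}[\phi_1]+\Rc_\vartheta$, where $\Rc_\vartheta$ is the corresponding remainder \eqref{R}.

By \eqref{center}, $|\int w_\vartheta\nabla\phi_1|\lesssim A/\vartheta$. Also $\sqrt\vartheta\,|(\nabla\phi_1)(y/\sqrt\vartheta)|\le|\nabla\phi_1(y)|$. So \eqref{xidot} and \eqref{drifttwo} give
\[
|\Rc_\vartheta|\lesssim\vartheta^{-1/2}A(\sqrt A+v)+\sqrt{s(1+D)} .
\]
By Cauchy's inequality and \eqref{N1}, the integral of this in $\varsigma'$ is $O(A^{1+c})$. The same holds for the error in \eqref{Ntheta}, because $A^{3/2}\theta_0^{-1/2}=A^{1+c_1/2}$. Powers of $\ell$ are absorbed by decreasing $c$.

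At the endpoint we replace $w$ by the centered stationary state. This changes $G(\varsigma,\theta_0)$ by $O(\theta_0\omega+|y_*|^2)=O(A^{1+c})$. With $\eta=p/(8\pi\theta_0)\le A^{c_1}$, the stationary state gives
\[
-G=p\int_0^\infty\frac{e^{-\eta x}}{1+x}\,dx=p\big(\log(1/\eta)-\gamma+O(\eta|\log\eta|)\big).
\]
Setting $H(p)=p(\log(8\pi\theta_0/p)-\gamma)$, we arrive at
\begin{equation}\label{nonlocal}
H(p(\varsigma))+\int_\varsigma^{\varsigma_1}\frac{p(\varsigma')\,d\varsigma'}{\varsigma'-\varsigma+\theta_0}=-G(\varsigma_1,\varsigma_1-\varsigma+\theta_0)+O(A^{1+c}).
\end{equation}

\step{Continuity of the scale}
Take $\varsigma_1=5$. The term $G$ in \eqref{nonlocal} is Lipschitz in $\varsigma$ with constant $O(A)$. Moreover $p\lesssim A/\ell$ on $[\frac12,5]$, and $H'\gtrsim\ell$ on the range of $p$. Let $\kk(\sigma)=1/(\sigma+\theta_0)$. For $\varsigma\le2$ and $h\le1$, the integral in \eqref{nonlocal} at $\varsigma$ minus the integral at $\varsigma+h$ equals
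\begin{multline*}
\big(p(\varsigma)-p(\varsigma+h)\big)\int_0^h\kk+\int_0^h\kk(\sigma)\big(p(\varsigma+\sigma)-p(\varsigma)\big)\,d\sigma\\
-\int_0^1\big(\kk(\sigma)-\kk(\sigma+h)\big)\big(p(\varsigma+h+\sigma)-p(\varsigma+h)\big)\,d\sigma+O(hA/\ell).
\end{multline*}
The first term has the sign of $H(p(\varsigma))-H(p(\varsigma+h))$, so it can be dropped. Fix a Lipschitz function $\zeta\ge0$ supported in $[\frac12,2]$ with $\zeta(1)=1$, and let
\[
\Theta(h)=\sup\{\zeta(\varsigma)|p(\varsigma+\sigma)-p(\varsigma)|:\ \tfrac12\le\varsigma\le2,\ 0\le\sigma\le h\}.
\]
Replacing $\zeta(\varsigma)$ by $\zeta(\varsigma+h)$ in the last integral costs $O(Ah)$. Since $\kk(\sigma)-\kk(\sigma+h)\le\min(\kk(\sigma),h/\sigma^2)$, we find
\[
\Theta(h)\le\frac C\ell\int_0^h\frac{\Theta(\sigma)}{\sigma+\theta_0}\,d\sigma+\frac{Ch}\ell\int_h^1\frac{\Theta(\sigma)}{\sigma^2}\,d\sigma+\frac{CA}\ell h+CA^{1+c}.
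\]
Let $W(h)=(A/\ell)\sqrt h+A^{1+c}(1+h/\theta_0)^{\kappa/\ell}$. If $\Theta$ is replaced by $W$, the two integral terms add up to at most $C(1/\ell+1/\kappa)W(h)$. For a large fixed $\kappa$, we conclude that $\sup\Theta/W\lesssim1$. As $\theta_0^{-\kappa/\ell}\le e^\kappa$, this gives
\begin{equation}\label{holder}
|q(1+h)-q(1)|\lesssim(A/\ell)\sqrt h+A^{1+c}\qquad(0\le h\le1).
\end{equation}

\step{The constant}
Take $\varsigma=1$ and $\varsigma_1=\Lambda$. By Taylor's formula and \eqref{fine},
\[
-G(\Lambda,\Lambda-1+\theta_0)=A(\Lambda)-\Lambda B(\Lambda)+O(A/\ell^2)=V+\int_1^\Lambda p(\varsigma)\Big(\frac1\varsigma+\frac1{\varsigma^2}\Big)d\varsigma+O(A/\ell^2).
\]
Insert this in \eqref{nonlocal}, and use $p=\varsigma q$. We get
\[
V=H(q)+\int_1^\Lambda\frac{q(\varsigma)\,d\varsigma}{\varsigma(\varsigma-1+\theta_0)}+O(A/\ell^2).
\]
The kernel has integral $\log(1/\theta_0)+O(1/\Lambda)$. Therefore
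\begin{equation}\label{Vq}
V=q\big(\log(8\pi/q)-\gamma\big)+\int_1^\Lambda\frac{q(\varsigma)-q(1)}{\varsigma(\varsigma-1+\theta_0)}\,d\varsigma+O(A/\ell^2).
\end{equation}
By \eqref{holder}, the integral is $O(A/\ell)$. Hence $q\log(1/q)=A(1+O(1/\ell))$, and this holds at all large times. It follows that $q\approx A/\ell$, and that $q(\tau')=q(1+O(\ell^{-1}\log\ell))$ for $|\tau'-\tau|\le2\log\ell$.

Use this last bound for $\varsigma-1\ge\ell^{-2}$, and \eqref{holder} for $\varsigma-1\le\ell^{-2}$. The integral in \eqref{Vq} is then $O(q\ell^{-1}\log^2\ell)$. Similarly, by \eqref{fine},
\[
B=-\int_\tau^\infty e^{\tau-\tau'}(q+e_1)\,d\tau'=-q\big(1+O(\ell^{-1}\log\ell)\big).
\]
Since $A=V+B$, the proposition follows.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{T1}]
Let $q_0=8\pi e^{-\gamma-2}$, and define $Z(\tau)\to\infty$ by $A=q_0e^{-Z}(Z+1)$. Proposition \ref{relation} says that
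\[
q=q_0e^{-Z}\big(1+O(Z^{-2}\log^2Z)\big).
\]
Since $A_\tau=-q_0e^{-Z}ZZ_\tau$, \eqref{fine} gives
\[
Z^2(\tau+1)-Z^2(\tau)=2+O(Z^{-2}\log^2Z).
\]
Thus $Z^2\sim2\tau$, and then $Z^2=2\tau+O(\log^3\tau)$. As $\lambda^2=sq/2\pi$, we obtain \eqref{law}.

The convergence in $C^1_{\rm loc}$ follows from \eqref{P1} and \eqref{P2}. For the weighted estimate it suffices to show $u\lesssim|x-x_*|^{-2}$ near $a$. For $|x-a|\le\sqrt s$ this is \eqref{P2}. For small $|x-a|\ge\sqrt s$, Corollary \ref{simple} and \eqref{S} show that $B(x,|x-a|/4)$ has mass at most $\eps_0$ during $[t-|x-a|^2/16,t]$. Lemma \ref{reg} then applies.
\end{proof}

\section{Existence and Stability of Blowup Solutions}\label{S5}
\begin{lemma}[Confinement]\label{confine}
Fix a window radius $\rho$ and a constant $C_1$. There are $\theta,C_2>0$ with the following property. Suppose that at time $t_0$
\[
u\le C_1\ \text{ on }\{|x-a|\ge\rho/32\},\qquad\int_{\rho/32\le|x-a|\le\rho}u\le\eps_0/8,\qquad F\le C_1 .
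\]
Then for $t_0\le t<\min(T,t_0+\theta)$,
\[
u\le C_2\ \text{ on }\{|x-a|\ge\rho/4\},\qquad\int_{B(a,3\rho)}r^ku(t)\le\int_{B(a,4\rho)}r^ku(t_0)+C_2(t-t_0).
\]
The same holds for finitely many disjoint windows, with the pointwise bounds taken outside all the corresponding discs.
\end{lemma}
\begin{proof}
Let $0\le\zeta\le1$ be a cutoff supported in $\{\frac1{16}\le|y|\le1\}$ and equal to $1$ on $\{\frac18\le|y|\le\frac12\}$. Initially $\int r^kw\zeta\le\eps_0/6$. Let $[t_0,t_1)$ be the largest subinterval of $[t_0,\min(T,t_0+\theta))$ on which $\int r^kw\zeta\le\eps_0/2$.

On this interval, Lemma \ref{reg} bounds $u$ on the circle $|x-a|=\rho/4$. In the exterior region of $\R^d$ we have $\pa_tu=\Delta u-\nabla\Phi\cdot\nabla u+u^2$, and $\nabla\Phi$ is bounded on compact time intervals. Comparison with the ODE $y'=y^2$ gives $u\le C_2$ there, if $\theta$ is small. So $(H_{\beta_0})$ holds for a fixed $\beta_0$.

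By Lemma \ref{diss} and \eqref{transport}, $\int r^kw\zeta$ varies by at most $C\theta^{1/3}$. For small $\theta$, it follows that $t_1=\min(T,t_0+\theta)$. The mass bound follows from \eqref{weak}, with a cutoff whose gradient is supported where $u\le C_2$. For several windows, the same continuity argument is run in all of them at once.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
After scaling, $u_0=R^2v_0(R(x-a))$, and the total mass is bounded uniformly in $R$. Fix a small window radius $\rho$. Then
\[
F(0)=-\frac{m_0(m_0-8\pi)}{4\pi}\log R+O(1)\to-\infty .
\]
So Lemma \ref{confine} applies at $t_0=0$, with constants independent of $R$. Lemma \ref{diss} gives $-F(0)\le C\log(C/\min(T,\theta))$. Hence $T\to0$ as $R\to\infty$, and $u$ is bounded outside $B(a,\rho/4)$ up to time $T$.

There is therefore at least one singular point, and there are finitely many by Lemma \ref{limit}. By the mass bound in Lemma \ref{confine},
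\[
8\pi\sum N\le(1+C\rho)(m_0+o(1)).
\]
As $\sum N$ is an integer, the theorem follows when $\rho$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $u_0\in\Oc_n$ and $u_{0,j}\to u_0$ in $\Xc$. Denote the solutions by $u_j$ and their maximal times by $T_j$. Continuous dependence gives $\liminf T_j\ge T$. We argue at one singular point $a$ of $u$; Lemma \ref{confine} is applied at all of them simultaneously.

\step{Confinement}
Choose $\rho$ small, so that $\mu_T(\overline B(a,4\rho))<8\pi+\eps_0/16$ and $r^k$ is very close to $1$ on this disc. By \eqref{Fprime}, the energy $F$ of $u$ is bounded above. So $u$ satisfies the hypotheses of Lemma \ref{confine} with strict inequalities and a fixed $C_1$, for all $t_0$ near $T$. Decrease $\theta$ so that $C_2\theta\le\eps_0/8$, and fix such a $t_0>T-\theta/2$. For large $j$ the lemma applies to $u_j$. Up to time $\min(T_j,t_0+\theta)$, the solution $u_j$ is then bounded outside the discs $B(a,\rho/4)$, and
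\begin{equation}\label{massj}
\int_{B(a,3\rho)}u_j\le8\pi+\eps_0/2 .
\end{equation}
Suppose we know that $T_j\to T$. Then these bounds hold up to $T_j$. By \eqref{massj} and quantization, each disc contains at most one singular point of $u_j$, and that point has $N=1$. So $u_{0,j}\in\Oc_n$. Since $\rho$ can be arbitrarily small, the theorem follows.

\step{The perturbed solutions stay concentrated}
Suppose instead that $T_j\ge T+2\delta$ along a subsequence, with $0<\delta<\theta/4$. By Lemma \ref{diss}, the functions $\sqrt{\Dc_\rho[u_j]}$ are bounded in $L^2(t_0,T+\delta)$. We may assume that they converge weakly to some $\mathcal G$.

For small $s_*$, put $t_*=T-s_*$ and $T'=T+s_*$. Then
\[
\lim_{j\to\infty}s_*^{-1/2}\int_{t_*}^{T'}\sqrt{\Dc_\rho[u_j]}\le\sqrt2\,\|\mathcal G\|_{L^2(t_*,T')},
\]
and the right side tends to $0$ with $s_*$. Combine this with \eqref{transport}, Corollary \ref{simple} for $u$, and continuous dependence up to time $t_*$. We see that, as $s_*\to0$ with $j\ge j(s_*)$ large enough, the solutions $u_j$ satisfy \eqref{S} with this $T'$ and with $\rho_0=\rho$. This holds for all $t$ with $2s_*e^{-\Lambda}\le T'-t\le2s_*$, where $\Lambda$ is any fixed number. So \eqref{crude} holds on this range. We mark by a hat the quantities of Section \ref{S41} defined with respect to $T'$.

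\step{The contradiction}
Let $A_*$ be the value of $A$ for $u$ at $t_*$. At this time $T'-t_*=2s_*$. Take $G$ as in the proof of Proposition \ref{relation}. Since $\hat\xi$ maximizes the Gaussian mass near $a$, convexity of $G$ and Lemma \ref{slow} give, for $u$,
\[
\hat B\ge\tfrac12G(1,2)\ge\tfrac12(B+A_*)\ge A_*/3 .
\]
Nondegeneracy of the maximum gives $|\hat\xi-\xi|\lesssim\sqrt{s_*}A_*$, and therefore $\hat\eps\lesssim A_*$. Increasing $j(s_*)$, we have $\hat B\ge A_*/4$ and $\hat\eps\lesssim A_*$ for $u_j$ at time $t_*$.

By \eqref{crude} and Gronwall's inequality, $\hat\eps\le C_\Lambda A_*$ over the next $\Lambda$ units of $\hat\tau$. At the end of this interval,
\[
\hat A\le CA_*+o(A_*),\qquad\hat B\ge e^\Lambda A_*/4-o(A_*),
\]
with $C$ independent of $\Lambda$. For large $\Lambda$ this gives $\hat V=\hat A-\hat B<0$, which is impossible. Hence $T_j\to T$.
\end{proof}

\appendix
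\section{Appendix: Estimates and inequalities}
Recall that $j_f=\nabla f-f\nabla\Psi_f$.

\begin{lemma}[Lower bound for the energy]\label{static}
Let $0\le f\in C^1(\R^2)$ be supported in $\overline B_2$, with mass at most $M_0$. Put $\eta=\|j_f\|_{L^1}$ and $M(x,\sigma)=\int_{B(x,\sigma)}f$. With constants depending on $M_0$,
\begin{gather}
M(x,\sigma)|M(x,\sigma)-8\pi|\lesssim\sigma\eta+\int_{|y-x|\ge\sigma}\frac\sigma{|y-x|}f(y)\,dy,\label{poho}\\
\int_{\sigma_0}^{\sigma_1}M(x,\sigma)|M(x,\sigma)-8\pi|\frac{d\sigma}\sigma\lesssim\sigma_1\eta+\int_{|y-x|\ge\sigma_0}f.\label{dini}
\end{gather}
Moreover, for every weight $\frac12\le\varrho\le2$,
\[
\int\varrho f\big(\log f-\tfrac12\Psi_f\big)\ge-C\log(2+\eta).
\]
\end{lemma}
\begin{proof}
For $Y=(y-x)\chi((y-x)/\sigma)$ we have $|\Pc_f[Y]|=|\int j_f\cdot Y|\le2\sigma\eta$. The points of $B(x,\sigma)$ contribute $2M-M^2/4\pi$ to $\Pc_f[Y]$. If $y$ is the farther point of a pair from $x$, and $|y-x|\ge\sigma$, then the kernel is $O(\sigma/|y-x|)$. This proves \eqref{poho}, and \eqref{dini} follows by integration. With $\Lambda=\log(2+\eta)$, splitting at $\sigma=1/(2+\eta)$ gives
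\begin{equation}\label{dini2}
\int_0^4M(x,\sigma)|M(x,\sigma)-8\pi|\frac{d\sigma}\sigma\lesssim\Lambda .
\end{equation}

For $x\in\overline B_2$ we have $\Psi_f(x)=\frac1{2\pi}\int_0^4M(x,\sigma)\frac{d\sigma}\sigma+O(1)$. Let $\sigma_x$ be the least $\sigma$ with $M(x,\sigma)=1$. If $M(x,1)<1$, then \eqref{dini2} gives $\Psi_f(x)\lesssim\Lambda$. Otherwise $\sigma_x\le1$, and \eqref{dini2} gives
\[
\Psi_f(x)\le4\log(1/\sigma_x)+C\Lambda .
\]

Among the discs $B(x,\sigma_x)$ with $\sigma_x\le1$, choose successively a smallest one that is disjoint from those already chosen. We get at most $M_0$ discs $B(x_i,\nu_i)$. Put $d_i(x)=\nu_i+|x-x_i|$. If $\sigma_x\le1$, then $d_i(x)\le3\sigma_x$ for some $i$. Define on $B_2$
\[
W=1+\sum_i\big(\nu_id_i^{-3}+d_i^{-1}\big),\qquad\omega_i=\min\Big(\log\frac{d_i}{\nu_i},\log\frac5{d_i}\Big)\ge0 .
\]
Then $\int_{B_2}W\lesssim1$, and $\log W\ge-2\log d_i-\omega_i$ for each $i$. Hence
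\[
\log W-\tfrac12\Psi_f\ge-C\Lambda-\sum_i\omega_i\qquad\text{on }B_2 .
\]
As a function of $\sigma=|x-x_i|\in[0,4]$, $\omega_i$ is bounded at both endpoints, and $|\omega_i'|\le1/(\nu_i+\sigma)$. Integrating by parts against $M(x_i,\sigma)-8\pi$, we find
\[
\int f\omega_i\lesssim1+\int_0^4\frac{|M(x_i,\sigma)-8\pi|}{\nu_i+\sigma}\,d\sigma\lesssim\Lambda ,
\]
by \eqref{dini2} and $M(x_i,\sigma)\ge1$ for $\sigma\ge\nu_i$. We conclude with the inequality $f\log f\ge f\log W-W$.
\end{proof}

\begin{lemma}[Rigidity]\label{rigid}
Let $0\le f\in C_c^\infty(\R^2)$ satisfy $f(0)=\max f=8$ and $\|f\|_{L^1}+\|f\|_{C^5}\le C_0$. Suppose $\|j_f\|_{L^1}\le C_0\eta$ with $\eta$ small. Then $|f-U|\lesssim R^{-4}$ on $B_R$, where $R=\eta^{-c}$. The constants depend only on $C_0$.
\end{lemma}
\begin{proof}
Write $\Psi=\Psi_f$. Since $\|j_f\|_{C^4}\lesssim1$, interpolation gives $\|j_f\|_{C^1}\lesssim\eta^{1/2}$. With the complex derivatives $\pa,\bar\pa$, let $\mathcal T=\pa^2\Psi-\frac12(\pa\Psi)^2$. It vanishes at infinity, and
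\[
\bar\pa\mathcal T=-\tfrac14(\pa f-f\pa\Psi).
\]
By Cauchy's integral formula, $\|\mathcal T\|_{C^1}\lesssim\|j_f\|_{L^1}+\|j_f\|_{C^1}\lesssim\eta^{1/2}$.

The real function $Q=e^{-(\Psi-\Psi(0))/2}$ satisfies $\pa^2Q=-\frac12\mathcal TQ$ and $f=2\Delta\log Q$. Since $|\Psi(y)-\Psi(0)|\lesssim\log(2+|y|)$ and $|\nabla\Psi|\lesssim1$, we get $\|\pa^2Q\|_{C^1(B_R)}\lesssim\eta^{1/2}R^C$. Every third derivative of $Q$ is a combination of first derivatives of $\pa^2Q$ and of its conjugate. So $\nabla^3Q$ obeys the same bound.

At the origin, $Q=1$ and $\nabla f=0$. Thus $\nabla Q(0)=j_f(0)/16=O(\eta^{1/2})$, and $f(0)=8$ gives $\Delta Q(0)=4+O(\eta)$. By Taylor's formula, $Q=1+|y|^2+O(\eta^{1/2}R^C)$ in $C^2(B_R)$. Since $U=2\Delta\log(1+|y|^2)$, the lemma follows for small $c$.
\end{proof}

\begin{lemma}[Expansion near a Dirac mass]\label{kernel}
Let $\phi$ be admissible, and let $w\ge0$ have bounded mass.
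\begin{enumerate}
\item[(i)] Let $\mathfrak m=\int_{B_1}w|y|$ and $\mathfrak e=|\int w\phi_1-8\pi|+\int w\psi$. Then
\[
|\Nc_w[\phi]|\lesssim\Big(\mathfrak m+\mathfrak e+\int_{|y|\ge1}\frac w{|y|}\Big)(\mathfrak m+\mathfrak e).
\]
\item[(ii)] Suppose that both $f=w$ and $f=U_{\nu,y_*}$ satisfy $|\int f\phi_1-8\pi|+\int f\min(|y|^2,|y|^{-1})\le\alpha\lesssim1$, and that $\int_{B_1}|w-U_{\nu,y_*}|\le\omega$. Then
\[
\Nc_w[\phi]=16\pi\hh'(0)\nu^2+O\big(\sqrt\omega\,\alpha+\alpha^{3/2}+\nu^3+|y_*|^2\big).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\varpi=(1+|y|^2)^{-1}$, and write $\hh_y=\hh(|y|^2)$. Define $\mathcal K$ by
\[
\frac{(\nabla\phi(x)-\nabla\phi(y))\cdot(x-y)}{|x-y|^2}=\hh_x\varpi(y)+\hh_y\varpi(x)-\hh_0\varpi(x)\varpi(y)+\mathcal K(x,y).
\]
We claim that
\begin{equation}\label{K}
|\mathcal K(x,y)|\lesssim\sqrt{\psi(x)\psi(y)}\,\big(\sqrt{\varpi(x)}+\sqrt{\varpi(y)}\big).
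\end{equation}
By symmetry we may assume $|y|\le|x|$. There are three cases.

If $|x|\le2$, write $\nabla\phi=\hh_0y+Y$, with $|Y|\lesssim|y|^3$ and $|\nabla Y|\lesssim|y|^2$. The quotient on the left equals $\hh_x$ at $y=0$, and it is $\hh_x+O(|x||y|)$ in general. The three explicit terms add up to $\hh_x+O(|y|^2)$.

If $|y|\le1$ and $|x|\ge2$, the quotient and the explicit terms are both $\hh_x+O(|y|/|x|)$.

If $|y|\ge1$, every term is $O(|x|^{-1}|y|^{-2})$. This proves \eqref{K}.

Now $\int w\varpi=8\pi+O(\mathfrak e)$ and $\int w\hh_y=8\pi\hh_0+O(\mathfrak e)$. So the explicit terms, integrated against $w(x)w(y)$, give $16\pi\int w\hh_y-64\pi^2\hh_0+O(\mathfrak e^2)$. Since $\Lc_0\phi(0)=-2\hh_0$,
\begin{equation}\label{NK}
\Nc_w[\phi]=-\frac1{4\pi}\iint\mathcal K(x,y)w(x)w(y)\,dxdy+O(\mathfrak e^2).
\end{equation}
Together with \eqref{K}, this proves (i).

For (ii), write $U_*=U_{\nu,y_*}$ and subtract the two versions of \eqref{NK}. By Cauchy's inequality,
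\[
|\Nc_w[\phi]-\Nc_{U_*}[\phi]|\lesssim\alpha^2+\int|w-U_*|\sqrt\psi\;\int(w+U_*)\sqrt\psi\lesssim(\sqrt{\omega\alpha}+\alpha)\sqrt\alpha .
\]
Since $U_*$ is stationary, $\Pc_{U_*}=0$, and so $\Nc_{U_*}[\phi]=-\langle U_*-8\pi\delta_0,\Lc_0\phi\rangle$. The function $\Lc_0\phi$ is radial with bounded Hessian, so replacing $y_*$ by $0$ costs $O(|y_*|^2)$. Finally $\nabla\Psi_{U_{\nu,0}}=-4y/(\nu^2+|y|^2)$, and stationarity gives
\[
\int U_{\nu,0}\,\Lc_0\phi=-\int U_{\nu,0}\frac{4\nu^2\hh_y}{\nu^2+|y|^2}=-32\pi\int_0^\infty\frac{\hh(\nu^2t)}{(1+t)^3}\,dt=-16\pi\hh_0-16\pi\hh'(0)\nu^2+O(\nu^3).
\]
This proves (ii).
\end{proof}

\begin{thebibliography}{99}
\bibitem{BZ} P. Biler and J. Zienkiewicz. Blowing up radial solutions in the minimal Keller-Segel model of chemotaxis. arXiv:1807.02633.
\bibitem{BC} F. Buseghin and C. Collot. Classification of the dynamics of radial solutions to the 2D parabolic-elliptic Keller-Segel system. arXiv:2606.20870.
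\bibitem{BDDM2} F. Buseghin, J. D\'avila, M. del Pino and M. Musso. Existence of finite time blow-up in Keller-Segel system. arXiv:2312.01475.
\bibitem{BDDM3} F. Buseghin, J. D\'avila, M. del Pino and M. Musso. Finite-time blow-up for the three dimensional axially symmetric Keller-Segel system. arXiv:2508.08103.
\bibitem{CLW} H. Chen, J.-M. Li and K. Wang. Blow up analysis for Keller-Segel system. arXiv:2210.12299.
\bibitem{CGMN} C. Collot, T.-E. Ghoul, N. Masmoudi and V. T. Nguyen. Refined description and stability for singular solutions of the 2D Keller-Segel system. \emph{Comm. Pure Appl. Math.} 75, 2022.
\bibitem{CGMNring} C. Collot, T.-E. Ghoul, N. Masmoudi and V. T. Nguyen. Collapsing-ring blowup solutions for the Keller-Segel system in three dimensions and higher. arXiv:2112.15518.
\bibitem{CGMNcol} C. Collot, T.-E. Ghoul, N. Masmoudi and V. T. Nguyen. Singularity formed by the collision of two collapsing solitons in interaction for the 2D Keller-Segel system. arXiv:2409.05363.
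\bibitem{GS} I. Glogi\'c and B. Sch\"orkhuber. Stable singularity formation for the Keller-Segel system in three dimensions. \emph{Arch. Ration. Mech. Anal.} 248, 2024.
\bibitem{HV} M. A. Herrero and J. J. L. Vel\'azquez. Singularity patterns in a chemotaxis model. \emph{Math. Ann.} 306, 1996.
\bibitem{HNS} T. Y. Hou, V. T. Nguyen and P. Song. Axisymmetric type II blowup solutions to the three-dimensional Keller-Segel system. arXiv:2502.19775.
\bibitem{LS} Y. Y. Li and I. Shafrir. Blow-up analysis for solutions of $-\Delta u=Ve^u$ in dimension two. \emph{Indiana Univ. Math. J.} 43, 1994.
\bibitem{Li} G. M. Lieberman. \emph{Second Order Parabolic Differential Equations}. World Scientific, 1996.
\bibitem{MZ} F. Merle and H. Zaag. Optimal estimates for blowup rate and behavior for nonlinear heat equations. \emph{Comm. Pure Appl. Math.} 51, 1998.
\bibitem{Mi} N. Mizoguchi. Refined asymptotic behavior of blowup solutions to a simplified chemotaxis system. \emph{Comm. Pure Appl. Math.} 75, 2022.
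\bibitem{RS} P. Rapha\"el and R. Schweyer. On the stability of critical chemotactic aggregation. \emph{Math. Ann.} 359, 2014.
\bibitem{SS} T. Senba and T. Suzuki. Chemotactic collapse in a parabolic-elliptic system of mathematical biology. \emph{Adv. Differential Equations} 6, 2001.
\bibitem{Su} T. Suzuki. \emph{Free Energy and Self-Interacting Particles}. Birkh\"auser, 2005.
\end{thebibliography}
\end{document}
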